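\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\ji}{\langle}
\newcommand{\jd}{\rangle}
\newcommand{\B}{\mathcal B}
\renewcommand{\O}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Generalized derivative Schr\"odinger equation]{Non-uniqueness in the energy space for the generalized derivative Schr\"odinger equations}
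\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem for the generalized derivative Schr\"odinger (gDNLS) equation
\[
\p_tu=i\p_x^2u+\mu\,|u|^{\a}\p_xu,\qquad x,t\in\R,\quad 0<\a<2,\quad \mu=\pm1 .
\]
For every $s<1/\a$ we show that a dense set of data in $H^s(\R)$ gives rise to two different solutions in $C([0,T]:H^s(\R))$. Both are classical for $t>0$, vanish nowhere, and are strong limits of smooth solutions. In particular, the problem is ill-posed in the energy space $H^1(\R)$ for all $0<\a<1$, and in $H^{1/2}(\R)$ for all $0<\a<2$. The proof builds an infinite chain of modulational instabilities, each of which triggers the next through a resonance that disappears at the integrable power $\a=2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the uniqueness of solutions to the initial value problem (IVP)
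\begin{equation}\label{gdnls}
\begin{cases}
\p_tu=i\,\p_x^2u+\mu\,|u|^{\a}\p_xu,\qquad x,t\in\R,\quad \mu=\pm1,\\
u(x,0)=u_0(x).
\end{cases}
\end{equation}
The equation is Hamiltonian. Its smooth solutions conserve the mass, the momentum and the energy,
\[
I_1=\int|u|^2,\qquad I_2=\im\int\bar u\,\p_xu,\qquad I_3=\int|\p_xu|^2-\frac{2\mu}{\a+2}\im\int|u|^\a\bar u\,\p_xu .
\]
The scaling index is $1/2-1/\a$. Thus for $0<\a<2$ the problem is $L^2$-subcritical, and $I_1$ and $I_3$ control the $H^1$-norm.

For $\a=2$ the equation is gauge equivalent to the integrable derivative nonlinear Schr\"odinger equation. Takaoka \cite{Ta} proved local well-posedness in $H^{1/2}(\R)$, and uniform continuity of the flow fails below this space \cite{BL}. Global well-posedness was obtained by Bahouri and Perelman \cite{BP} in $H^{1/2}(\R)$ and by Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV} in $L^2(\R)$. For $\a>2$, Santos \cite{Sa} proved local well-posedness for small data in $H^{1/2}(\R)$.

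For $\a<2$, Hayashi and Ozawa \cite{HO} constructed global weak solutions in $H^1$, leaving their uniqueness open. They also proved local well-posedness in $H^2$ for $\a\ge1$. Pineau and Taylor \cite{PT} established global well-posedness in $H^1(\R)$ for $\sqrt3<\a<2$. They asked for the smallest power for which this holds, and whether \eqref{gdnls} is well-posed or ill-posed in $H^{1/2}(\R)$ for some $1<\a<2$. The first question also underlies the stability theory of solitary waves in \cite{LSS}, which presupposes an $H^1$-flow.

For $0<\a<1$, Linares, Ponce and Santos \cite{LPS1,LPS2}, following Cazenave and Naumkin \cite{CN}, proved local well-posedness for regular data in weighted spaces satisfying $\inf\ji x\jd^m|u_0(x)|>0$, with $m>1/\a$. It is natural to ask whether such a special class can be replaced by the energy space. Our main result shows that it cannot.

\begin{theorem}\label{main}
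Let $0<\a<2$, $\mu=\pm1$ and $1/2<s<1/\a$. There is a dense set of $u_0\in H^s(\R)$ for which the IVP \eqref{gdnls} has two solutions
\[
u^+,\,u^-\in C([0,T]:H^s(\R)),\qquad T=T(u_0)>0,
\]
which do not coincide on any interval $[0,T']$, $T'>0$. Moreover:

{\rm(i)} $u^\pm$ are classical solutions for $t>0$, and $|u^\pm|\ge c\ji x\jd^{-1/\a}$ on $\R\times[0,T]$ for some $c>0$;

{\rm(ii)} each of them is the limit in $C([0,T]:H^s(\R))$ of a sequence of solutions in $C([0,T]:H^\infty(\R))$;

{\rm(iii)} they conserve $I_1$ and $I_2$, and also $I_3$ if $s\ge1$.
\end{theorem}

By (ii), well-posedness cannot be restored by asking for uniqueness only in an auxiliary space.

\begin{corollary}\label{cor}
Let $0<\a<2$ and $s<1/\a$. There is no nonempty open set in $H^s(\R)$ on which, for some $T'>0$, the flow of smooth solutions extends to a continuous map into $\mathcal D'(\R\times(0,T'))$. In particular, \eqref{gdnls} is ill-posed in $H^1(\R)$ for $0<\a<1$, and in $H^{1/2}(\R)$ for $0<\a<2$.
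\end{corollary}

\begin{remark}
(a) Corollary \ref{cor} answers the question of \cite{PT} on $H^{1/2}(\R)$. By \cite{Ta}, the range $\a<2$ in that statement is sharp. For their first question it shows that $\a\ge1$ is necessary. We do not study here the range $s\ge1/\a$.

(b) The number $1/\a$ is unbounded as $\a\to0$. For example, uniqueness fails in $H^2(\R)$ for $\a<1/2$.

(c) By (i), the phenomenon is not caused by the singularity of $|u|^\a$ at zeros of $u$. There is no conflict with \cite{LPS2}: our data are less regular, and decay more slowly, than the data considered there.
\end{remark}

Non-uniqueness for one-dimensional dispersive equations was found by Christ \cite{Ch} for generalized solutions in negative Sobolev spaces; see \cite{GMPR,Pe} for recent results on singular periodic solutions. The solutions in Theorem \ref{main} are of a different nature, since they are bounded, continuous and approximated by smooth solutions of the same equation.

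Let us describe the mechanism. On a constant background of height $B$, a wave packet of amplitude $B/2$ and frequency $\sim N$ is modulationally unstable \cite{BF}, with growth rate $\sim NB^\a$. We take $B$ slightly larger than $N^{-1/\a}$. The packet is then small in $H^s$ for $s<1/\a$, and yet it amplifies a sideband by any given power of $N$ in a time $N^{-c}$. We place the packet in a distant valley of the background, so that the instability stops when it leaves.

The amplified sideband, of frequency $7N$, then meets three auxiliary waves near the origin. Because of the resonance
\begin{equation}\label{res}
7=6+3-2,\qquad 7^2=6^2+3^2+(-2)^2,
\end{equation}
the collision leaves behind a low-frequency trace. When $\a\ne2$ this trace can be prescribed. We choose it to be the difference of two given solutions with nearby data. These are thereby replaced by two solutions whose data differ only by the seed of the sideband, which is far smaller. Iterating, we obtain equal data.

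Cascades from high to low frequencies were used to produce non-uniqueness in \cite{Ch} and, for the Navier--Stokes equations, in \cite{CP,CDP,HQSZ}. We also borrow the non-vanishing background from \cite{CN,LPS1}, the gauge transformation from \cite{HO}, the formalism of resonant geometric optics from \cite{JMR}, and the expansion in powers of an unstable mode from Grenier \cite{Gr}.

Section 2 contains the choice of the background and a stability lemma. In Section 3 we invert the equation linearized at a wave packet. Theorem \ref{main} is proved in Section 4.

\subsection{Notation}
The reflection $x\to-x$ allows us to take $\mu=1$. From now on functions are written as $u(t,x)$, with $0\le t\le T\le1$. We set $\ji x\jd=(1+x^2)^{1/2}$ and
\[
\PP(u)=\p_tu-i\p_x^2u-|u|^\a\p_xu,\qquad
\|w\|_{J,L}=\sum_{i+j\le J}L^{-i-j}\|x^i\p_x^jw\|_2 .
\]
The space defined by this norm is $\Sigma^J$. We write $f\simeq g$ if $cg\le f\le Cg$. We fix an even function $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Multiplicative constants may depend on all fixed parameters, but never on the frequency $N$.

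\section{Preliminary Estimates}

\subsection{The background}
We choose, in this order, $\eta>0$ small, $\delta>0$ small and $p$ large, depending only on $\a$ and $s$. We put
\[
m=\frac1\a-\eta,\qquad C_1=3+\frac2\a,\qquad N_k=2^{p^k},
\]
and require $m>1/2$ and $\a m>9/10$. For $0\le r<1$ let
\[
h(r)=\frac1{2\pi}\int_0^{2\pi}|1+\sqrt r\,e^{i\theta}|^\a\,d\theta-1=\sum_{n\ge1}\binom{\a/2}{n}^2r^n .
\]
Note that $rh'(r)$ is increasing. To each $N=N_k$ we attach the numbers $\kappa,\e,\tau,B$ defined by
\begin{equation}\label{par}
\kappa=N^\delta,\quad \e=N^{-20C_1},\quad \tau=400\,C_1p\,\kappa^{-2}\log N,\quad \tfrac74NB^\a h'(\tfrac14)=\kappa^2 .
\end{equation}
We add the index $k$ when needed. Observe that $e^{-\kappa_k^2\tau_k}=\e_{k+1}^{20}$.

The \emph{valley} $\mathcal V=\mathcal V_k$ is the $N^{1/2}$-neighborhood of $[-141N\tau,-126N\tau]$. For all large $k$ we set $\B_0=B$ on this last interval. Outside the valleys we set $\B_0=\ji x\jd^{-m}$, and in between we interpolate $\log\B_0$ with a smooth cutoff. Then
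\begin{equation}\label{B0}
c\ji x\jd^{-1/\a}\le\B_0\le\ji x\jd^{-m},\qquad |\p_x^j\log\B_0|\le C_j\ji x\jd^{-j/3}\quad(j\ge1).
\end{equation}
For $|x|\le CN$ we have $\B_0\ge B$, and $\B_0\ge cN^{-m}$ off $\mathcal V$. Since $B\simeq N^{(2\delta-1)/\a}$ and $\a<2$, our choice of $\eta$ and $\delta$ gives, for $|x|\le CN$,
\begin{equation}\label{small}
\begin{aligned}
&NB\,\B_0^{\a-1}\le N^{1/2-10\eta},\\
&NB^2\B_0^{\a-2}\le\kappa^{-10}\quad\text{and}\quad B\le\kappa^{-2}\B_0\qquad\text{off }\mathcal V .
\end{aligned}
\end{equation}

\begin{lemma}\label{back}
There is a function $\B=\B_0e^{\phi}$ on $[0,1]\times\R$, with $\phi(0)=0$ and $|\p_t^i\p_x^j\phi|\le C_{ij}\ji x\jd^{-(1+j)/3}$, such that $\PP(\B)$ and its derivatives decay faster than any power of $|x|$. Moreover $\phi=0$ wherever $\B_0$ is locally constant.
\end{lemma}

\begin{proof}
With $\ell=\log\B_0+\phi$ the equation reads $\p_t\phi=i(\ell_{xx}+\ell_x^2)+e^{\a\re\ell}\ell_x$. Start the Picard iteration from $\phi=0$. By \eqref{B0}, the $n$-th increment has $j$-th derivative $O(\ji x\jd^{-(n+j)/3})$. It vanishes where $\B_0$ is locally constant. Take a Borel sum of the increments.
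\end{proof}

\begin{lemma}\label{local}
Let $J\ge J_0(\a)$, $u_0-\B_0\in\Sigma^J$ and $|u_0|\simeq\B_0$. Then \eqref{gdnls} has a unique local solution $u\in\B+C([0,T]:\Sigma^J)$ with $|u|\simeq\B_0$. It can be continued as long as these bounds hold. It remains in $\B+\Sigma^{J'}$, $J'>J$, if it starts there.
\end{lemma}

\begin{proof}
Let $w=u-\B$. Any derivative of $|u|^\a u_x-|\B|^\a\B_x$ is a sum of terms
\begin{equation}\label{chain}
O(\B_0^{1+\a})\prod_{l=1}^r\frac{|\p_x^{j_l}w|}{\B_0},\qquad r\ge1 .
\end{equation}
By \eqref{B0} and Sobolev's inequality,
\begin{equation}\label{sob}
\|L^{-j}\B_0^{-1}\p_x^jw\|_\infty\le CL^{1+1/\a}\|w\|_{J,L},\qquad j\le J/2+2,\quad L\ge1 .
\end{equation}
At most one factor in \eqref{chain} is not covered by \eqref{sob}, and its denominator is absorbed by the prefactor. The only term with $J+1$ derivatives is $|u|^\a\p_x^{J+1}w$, which is integrated by parts. This gives the energy estimate in $\Sigma^J$, and at each higher level an estimate which is linear in the top norm. The lower bound persists because $|\p_tu|\le C\B_0$. Two solutions satisfy
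\begin{equation}\label{diff}
\frac d{dt}\|u-\tilde u\|_2^2\le C\big\|\B_0^{\a-1}(|u_x|+|\tilde u_x|)\big\|_\infty\|u-\tilde u\|_2^2 .
\end{equation}
The same estimates show that the scheme $\p_tu^{n+1}=i\p_x^2u^{n+1}+|u^n|^\a\p_xu^{n+1}$ is bounded in $\B+\Sigma^J$ and contracts in $L^2$ for small $T$. The lemma follows by the classical energy method.
\end{proof}

\subsection{Stability}
For a non-vanishing function $U$ let $g=|U|^\a$ and $\Phi[U]=\frac12\int_0^xg$. The substitution $w=e^{i\Phi[U]}z$ turns the linearized equation $\PP'(U)w=0$ into
\begin{equation}\label{lin}
\p_tz=i\p_x^2z+V_1z+V_2\bar z,
\end{equation}
where, with $\Phi=\Phi[U]$,
\begin{equation}\label{pot}
V_1[U]=i\Big(-\p_t\Phi+\frac{g^2}4+\frac\a2\,g\im\frac{U_x}U\Big),\qquad V_2[U]=\frac\a2\,g\,\frac{U_x}{\bar U}\,e^{-2i\Phi}.
\end{equation}
Since $V_1$ is imaginary, the $L^2$-norm grows at most by the factor $\exp\int\|V_2\|_\infty dt$.

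We write $U\in\mathcal S(n,\theta)$ if $[0,T]$ can be divided into at most $n$ intervals, on each of which the propagator of \eqref{lin} has norm at most $\theta$ in $L^2$. The next lemma will be applied to \eqref{lin} conjugated by the free group.

\begin{lemma}\label{pert}
Let $M_1(t)$ and $M_2(t)=M_1+M'+M''$ be bounded real-linear operators on $L^2$, for $t$ in an interval $I$. Suppose that the propagator of $\dot z=M_1z$ has norm at most $\theta\le4$, and that
\[
\int_I\|M'\|+\sup_{t',t\in I}\Big\|\int_{t'}^tM''\Big\|\,\Big(1+\int_I\|M_1\|+\int_I\|M_2\|\Big)\le\epsilon\ll1 .
\]
Then the propagator of $\dot z=M_2z$ has norm at most $\theta+C\epsilon$.
\end{lemma}

\begin{proof}
Let $Y(t)=\int_{t'}^tM''$ and $\tilde z=(1-Y)z$. Then $\p_t\tilde z=M_1\tilde z+(M'+M_1Y-YM_2)z$. Apply Duhamel's formula.
\end{proof}

\begin{lemma}\label{stab}
Given $C_*$, the following holds for $A\ge A_0(\a,C_*)$, $J\ge J_0(\a)$ and $N$ large. Suppose that $U\in\mathcal S(C_*\log N,3)$, that $U=\B$ for $|x|\ge N^2$, and that
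\[
|U|\simeq\B_0,\qquad |\p_{t,x}^\gamma U|\le C_\gamma N^{2|\gamma|}\B_0\ \text{ for all }\gamma,\qquad |\PP(U)|\le N^{-A}.
\]
Then the solution $u$ with datum $U(0)$ exists on $[0,T]$, and
\[
\sup_t\|u-U\|_{J,N^6}\le N^{-A/3},\qquad \|V_l[u]-V_l[U]\|_\infty\le N^{-1},\quad l=1,2 .
\]
\end{lemma}

\begin{proof}
Let $L=N^6$. By interpolation and Lemma \ref{back}, $\|\PP(U)\|_{J,L}\le CN^{3-A/2}$. We argue by continuity, assuming that $\|u-U\|_{J,L}\le N^{-A/4}$. This already gives $|u|\simeq\B_0$ and, by the equation, the bound on the potentials.

Put $z=e^{-i\Phi[U]}(u-U)$ and $G=|u|^\a-|U|^\a$. Then
\[
\p_tz-i\p_x^2z-G\p_xz-V_1[U]z-V_2[U]\bar z=-e^{-i\Phi[U]}\PP(U)+Q(z),
\]
where $Q(z)$ is at least quadratic and contains no derivative of $z$. A second gauge factor $\exp(\frac i2\int_0^xG)$ removes $G\p_x$ and changes the potentials by $O(N^{-1})$. Hence the left side has a propagator of norm at most $4$ on each interval of the partition.

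Apply $L^{-i-j}x^i\p_x^j$ with $i+j\le J$. We have $|\p_x^jV_l[U]|\le CL^j$ for $j\ge1$, and $[x/L,\p_x^2]=-2\p_x/L$. So the commutators with the linear terms are bounded in $L^2$ by $C\|z\|_{J,L}$. The commutator with $G\p_x$ and the term $Q(z)$ obey the same bound, by the argument in \eqref{chain}--\eqref{sob}. Here the power of $L$ lost in \eqref{sob} does not depend on $J$.

After a bounded number of additional subdivisions, each interval therefore costs at most a factor $5$. We obtain $\|z\|_{J,L}\le C\,5^{C_*\log N}N^{3-A/2}$, which closes the argument.
\end{proof}

\section{Linear Estimates}

Throughout this section $N=N_{k+1}$ is large, and $\kappa,\e,\tau,B,\mathcal V$ are attached to it. With a constant $C_0=C_0(\a)\ge1$ to be fixed in Section 4, we set
\[
K=N_k^{C_0},\qquad R=K^{100},\qquad t_*=10\tau,\qquad \tau_\pm=\tau\pm N^{-1/2}.
\]
In expressions $K^C$ the exponent depends only on $\a$. Since $p$ is large, $K^C\le\kappa^{1/100}$ for all such exponents that occur. We are given a function $v$ with
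\begin{equation}\label{v}
|v|\simeq\B_0,\qquad|\p_{t,x}^\gamma v|\le C_\gamma K^{|\gamma|}\B_0\ \text{ for all }\gamma,\qquad v=\B\ \text{ for }|x|\ge2K .
\end{equation}

All iterations below are finite. We call an error \emph{negligible} if it can be made smaller than any prescribed power of $N^{-1}$ by taking the number of iterations, and the integer $J$ in Section 4, large enough. Our functions have derivatives of each order $j$ bounded by $C_jN^{C(1+j)}$. By interpolation, derivatives of negligible functions are again negligible.

\subsection{The equation for the perturbation}
Let
\[
y=x-14N(t-t_*),\qquad X=\p_x+(14N)^{-1}\p_t .
\]
Thus $Xy=0$. For a weight $\varrho$ we write $F=\O(\varrho)$ if
\[
|X^i\p_x^jF|\le C_{ij}K^{i+2j}\varrho\qquad\text{for all }i,j\ge0 .
\]
A time derivative then costs $NK^2$. For a function of $x$ alone, the condition means that each derivative costs $K$.

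Let $\mathcal G=\{t\le11\tau\}\cup\{|x|\ge R/4\}$. Let $\Theta(t,x)$ be a smooth cutoff which equals $1$ on $\mathcal G$. For $t\ge12\tau$ we take it independent of $t$ and equal to $0$ on $|x|\le R/8$. With $g=|v|^\a$ put
\[
\Phi=\frac12\int_0^x\Big(g(0,x')+\int_0^t(\Theta\,\p_tg)(t',x')\,dt'\Big)dx',\qquad b=e^{-i\Phi}v .
\]
Then $\p_x\Phi=g/2$ on $\mathcal G$. Let $V_1,V_2$ be the expressions \eqref{pot}, formed with $v$ and this $\Phi$, and multiplied by $\Theta$. For $|x|\ge2K$ we have $g\le C\ji x\jd^{-9/10}$ and $|\p_tg|\le Cg\ji x\jd^{-1/3}$. Hence
\begin{equation}\label{Vsmall}
V_1,V_2=\O\big(K^C\one_{\{t\le12\tau\}}+K^{-20}\big).
\end{equation}
Define
\begin{align*}
H(z)&=|b+z|^\a-|b|^\a,\qquad H_0(z)=\tfrac i2gH(z)z+e^{-i\Phi}v_x\big(H(z)-H'(0)z\big),\\
\M(z)&=\p_tz-i\p_x^2z-V_1z-V_2\bar z-H(z)\p_xz-H_0(z).
\end{align*}
A direct computation gives
\begin{equation}\label{model}
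\PP(v+e^{i\Phi}z)=\PP(v)+e^{i\Phi}\M(z)\qquad\text{on }\mathcal G .
\end{equation}

\subsection{Profiles}
For $\nu=(j,l,n)\in\Z^3$ let
\[
e_\nu=e^{i(\xi_\nu x-\omega_\nu t)},\qquad\xi_\nu=jN+n\kappa,\qquad\omega_\nu=lN^2+n(14N\kappa+\kappa^2).
\]
Then $(\p_t-i\p_x^2)(Fe_\nu)=e_\nu(\p_t+2\xi_\nu\p_x-i\p_x^2+i\Omega_\nu)F$, where
\[
\Omega_\nu=\xi_\nu^2-\omega_\nu=(j^2-l)N^2+2(j-7)nN\kappa+(n^2-n)\kappa^2 .
\]
We set $\nu_j=(j,j^2,0)$, and we call $\nu_c=(7,49,1)$ the \emph{carrier}. The modes $\nu_j$, $j\in\Z$, and $(7,49,n)$, $n\in\Z$, are called \emph{resonant}. In particular the zero mode is resonant.

A \emph{profile} is a sum $Z=\sum Z_\nu(t,x)e_\nu$, where $\nu$ ranges over a bounded number of fixed cosets of $\Z\nu_c$. Bounds on profiles are always understood with an extra factor $C_M\ji\nu\jd^{-M}$, for every $M$. We regard a profile as a smooth function of $(t,x)$ and three angles. Products, compositions and $\M$ then act on profiles, and they commute with evaluation.

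On each coset, $\Omega_\nu\ge cN^2\ji\nu\jd^2$ outside a fixed finite set. So a profile has finitely many resonant modes, and
\begin{equation}\label{ell}
|\Omega_\nu|\ge cN\kappa\qquad\text{for its non-resonant modes.}
\end{equation}

For $j\ne0$ we introduce the tubes and the collision box
\[
\T_j=\{|x-2jN(t-t_*)|\le CR(1+\kappa t)\},\qquad\mathcal Q=\{|x|+N|t-t_*|\le CR\}.
\]
The constants $C$ may increase at each of our finitely many operations. Two different tubes meet only in $\mathcal Q$. The tube $\T_7$ lies in $\{v=B\}$ for $t\le\tau_-$, and outside $\mathcal V$ for $t\ge\tau_+$.

Let $\mathbb G_j=\Z\nu_j$ for $j\ne0,7$, and $\mathbb G_7=\Z\nu_7+\Z\nu_c$. Any two of these groups meet only at $0$. We require of all profiles that
\begin{itemize}
\item $Z_0$ is supported in $|x|\le CN$;
\item $Z_\nu$ is supported in $\T_j$ if $\nu\in\mathbb G_j\setminus\{0\}$;
\item $Z_\nu$ is supported in $\mathcal Q$ for all other $\nu$.
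\end{itemize}
These conditions are preserved by conjugation and products. They are also preserved by composition for profiles with spectrum in $\Z\nu_c$. We denote by $\T$ the finite union of the tubes involved.

Let $\lambda_0(t)$ decrease smoothly from $1$ to $0$ on $[\tau_-,\tau_+]$, and let $\lambda_1(t)$ increase from $0$ to $1$ on $[11\tau,12\tau]$. Set
\[
\rho(t)=\exp\Big(-\kappa^2\int_t^\infty\lambda_0\Big),\qquad
\varpi(t)=1+\frac{\one_{[0,12\tau]}}{\tau}+N^{1/2}\one_{[\tau_-,\tau_+]}+\frac N{R^2}\one_{\{|t-t_*|\le R^2/N\}} .
\]
Note that $\int_0^T\varpi\le C$. We use two kinds of weights $\varrho$. Either $\varrho$ is a constant multiple of $\rho(t)$, or $\varrho$ is a constant. In the second case we require the profiles to be \emph{quiet}, meaning that the modes in $\mathbb G_7\setminus\Z\nu_c$ vanish for $t\le2\tau$. Since the tubes are disjoint at those times, products of quiet profiles are quiet.

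The classes $\A(\varrho)$ of amplitudes and $\F(\varrho)$ of forcing terms are defined by the following bounds.
\[
\begin{array}{l|c|c}
&\A(\varrho)&\F(\varrho)\\ \hline
\nu\ne0\text{ resonant}&\O(\varrho)&\O(\varpi\varrho)\\
\nu\text{ non-resonant}&\O(N^{-1/2}\varrho)&\O(\kappa N^{1/2}\varrho)\\
\nu=0&\O(N^{-1/2}\varrho)&\O\big(N^{-1/2}(\varpi+N\kappa^{-2}\one_\T)\varrho\big)
\end{array}
\]

\subsection{The reduced operator}
Fix $a\in C_c^\infty(\R)$ with $0\le a\le1/2$ and $a=1/2$ near $0$. With $a=a(y)$, set
\begin{gather*}
\vartheta=7NB^\a h(a^2)\int_0^t\lambda_0,\\
\Gamma_1=7NB^\a\big(h(a^2)+a^2h'(a^2)\big),\qquad\Gamma_2=7NB^\a a^2h'(a^2)e^{2i\vartheta}.
\end{gather*}
By \eqref{par}, $|\Gamma_2|\le\kappa^2$, with equality where $a=1/2$. We define $(\LL_0Z)_\nu=i\Omega_\nu Z_\nu$ on non-resonant modes. On a resonant mode $\nu=(j,j^2,n)$ we define
\begin{equation}\label{red}
\begin{aligned}
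(\LL_0Z)_\nu={}&(\p_t+2jN\p_x+i\Omega_\nu)Z_\nu+\lambda_1(2n\kappa\p_x-i\p_x^2)Z_\nu\\
&-\one_{\{j=7\}}\,i\lambda_0\big(\Gamma_1Z_\nu+\Gamma_2\overline{Z_{2\nu_c-\nu}}\big).
\end{aligned}
\end{equation}

To preserve supports we truncate the free group. For $0\le r\le1$ let $k_r$ be the kernel of the multiplier $e^{-ir\xi^2}\chi(\xi/K^3)$, and put
\[
D(r)F=F+\big(\chi(\cdot/K^5)(k_r-k_0)\big)*F .
\]
Then $D(0)=I$. The operator $D(r)$ enlarges supports by at most $2K^5$, and its norm on $L^\infty$ is at most $CK^8$. By non-stationary phase, $k_r$ is negligible for $|x|\ge K^5$. Since $\p_x$ costs only $K^2$, it follows that $(\p_r-i\p_x^2)D(r)F=\O(K^{-M})$ for every $M$ when $F=\O(1)$.

We define a propagator $\mathcal U(t,t')$ for \eqref{red} in two steps. First solve the equation without the $\lambda_1$-term; this is an ODE along the lines $x-2jNt=\text{const}$. Then translate by $2n\kappa r$ and apply $D(r)$, where $r=\int_{t'}^t\lambda_1$. Since $\lambda_0$ vanishes before $\lambda_1$ is switched on, this solves $\LL_0Z=0$ up to a negligible error.

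The approximate inverse $E$ of $\LL_0$ is defined as follows. On non-resonant modes we divide by $i\Omega_\nu$. On resonant modes we first extend $F$ to $t<0$ at fixed $y$ by Seeley's linear extension operator \cite{Se}, acting on the time scale $1/N$. The extension vanishes near $t=-1/N$ and satisfies the same $\O$-bounds. We then set
\[
EF=\int_{-1/N}^t\mathcal U(t,t')F(t')\,dt' .
\]

The leading part of the wave packet is the profile $Z^\sharp$ with the single mode $\nu_c$. Its amplitude is $Ba(y)e^{i\vartheta}$ for $t\le11\tau$, and it is continued by $\mathcal U$ afterwards. Thus $Z^\sharp=\O(K^8B)$.

We call $Z^0$ a \emph{packet} if its spectrum lies in $\Z\nu_c$ and $Z^0-Z^\sharp$ belongs to $\A(B)$ on $[0,T]$ and to $\A(\kappa^{-1/2}B)$ on $[0,11\tau]$. By \eqref{small}, a packet satisfies $Z^0=\O(\B_0)$ and $|b+Z^0|\simeq\B_0$.

\begin{lemma}\label{linear}
Let $Z^0$ be a packet and $\LL=\M'(Z^0)$.

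{\rm(a)} $E$ maps $\F(\varrho)$ into $\A(K^9\varrho)$, and $\LL_0E-I$ is negligible.

{\rm(b)} $\LL-\LL_0$ maps $\A(\varrho)$ into $\F(K^{-15}\varrho)$, and into $\F(\kappa^{-2/5}\varrho)$ on $[0,11\tau]$.

{\rm(c)} $\M(Z^\sharp)$ belongs to $\F(K^{-10}B)$, and to $\F(\kappa^{-2/3}B)$ on $[0,11\tau]$.
\end{lemma}

\begin{proof}
(a) For non-resonant modes use \eqref{ell}. For $j\ne7$ the ODE is pure transport. For $j=7$ and $n\ne1$ it couples the modes $n$ and $2-n$, and
\[
\frac d{dt}\big(|Z_\nu|^2+|Z_{2\nu_c-\nu}|^2\big)\le2\lambda_0\kappa^2\big(|Z_\nu|^2+|Z_{2\nu_c-\nu}|^2\big).
\]
So its propagator is bounded by $\rho(t)/\rho(t')$. For quiet profiles only $t'\ge2\tau$ contributes, and there is no growth. For $n=1$, removing the factor $e^{i\vartheta}$ leaves the equation $\dot Z=i\lambda_0|\Gamma_2|(Z+\bar Z)$. It is nilpotent, so its propagator is $O(\kappa^2\tau)=O(\log N)$. By Duhamel's formula each $y$-derivative of these propagators costs at most $C(\log N)^2$.

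After the substitution $t'=t-t''$, the field $X$ falls either on $F$ or on coefficients which vary in time at a rate at most $N^{1/2}$. There is no boundary term, thanks to the extension. It remains to use $\int\varpi\le C$ and the bound on $D(r)$. For the zero mode we also use that a vertical line spends a time at most $C\kappa R/N$ within distance $2K^5$ of $\T$. The support conditions are clearly preserved.

(b) Consider first the constant coefficient terms omitted from $\LL_0$. On non-resonant modes they are $\O(N^{1/2}K^2\varrho)$, which is a gain of $K^2/\kappa$. On resonant modes they multiply the amplitude by $\O(\kappa K^4)$ and vanish for $t\ge12\tau$. This is a gain of $\kappa K^4\tau\le K^5/\kappa$. The potentials are handled by \eqref{Vsmall}, since the conjugate of a nonzero resonant mode is non-resonant.

Let $\mathcal K$ be the linearization of $H(z)\p_xz+H_0(z)$ at $Z^0$. By the first line of \eqref{small},
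\begin{equation}\label{K}
\mathcal KZ=\O(N^{1/2-9\eta}\varrho).
\end{equation}
Off $\T$ only the zero modes of $Z$ and $Z^0$ are present, and there the bound improves to $\O(N^{-1}\varrho)$. This is sufficient for the non-resonant modes of $\mathcal KZ$, for its zero mode, and for all modes in $\mathcal Q$.

We are left with the nonzero resonant modes of $\mathcal KZ$ outside $\mathcal Q$. We may discard $H_0$ and the zero and non-resonant modes of $Z$ and $Z^0$, and replace $\p_x$ by $ijN$. Each of these changes costs $\O(N^{-9\eta}\varrho)$. What remains is supported in $\T_7$ and maps the modes $(7,49,n)$ among themselves. It is the linearization at $Z^0_{\nu_c}e_{\nu_c}$ of
\begin{equation}\label{avg}
z\longmapsto\frac{7iN}{2\pi}\int_0^{2\pi}H(e^{i\theta}z)\,d\theta\;z=7iN|b|^\a\,h\big(|z|^2/|b|^2\big)\,z .
\end{equation}
For $t\ge\tau_+$ this linearization is $\O(K^C\kappa^{-10})$, by \eqref{small}. On $[\tau_-,\tau_+]$ it is $\O(\kappa^2)$, which is much smaller than $\varpi$. For $t\le\tau_-$ we have $|b|=B$, and it agrees with the $\Gamma$-terms in \eqref{red} up to $\O(\kappa^{3/2})$. This last error is a gain of $\kappa^{3/2}\tau\le K\kappa^{-1/2}$. This proves (b).

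(c) The same estimates apply to $\M(Z^\sharp)$. For $t\le\tau_-$ the term \eqref{avg} is now cancelled exactly by $\p_t\vartheta$. For $t\ge12\tau$ the potentials contribute $\O(K^{-20}K^8B)$.
\end{proof}

It follows that $I-\LL E$ gains a factor $K^{-6}$ in $\F$, and a factor $\kappa^{-1/3}$ on $[0,11\tau]$. We write $\LL^{-1}=E\sum_{i<i_0}(I-\LL E)^i$, with $i_0$ so large that $\LL\LL^{-1}-I$ is negligible. This real-linear operator preserves spectra of the form $\pm\nu+\Z\nu_c$. Since $F=\O(\varrho)$ implies $F\in\F(N^{1/2}\varrho)$, we have the crude bound
\begin{equation}\label{crude}
F=\O(\varrho)\quad\Longrightarrow\quad\LL^{-1}F=\O(N\varrho).
\end{equation}

Near the collision we need a sharper bound. Let $I_*=\{|t-t_*|\le2R^2/N\}$.

\begin{lemma}\label{slab}
Suppose that $F$ vanishes before $I_*$ and that $F=\O(N\varrho)$ on $I_*$. Let $F^\flat$ be obtained by integrating the resonant modes of $F$ along their characteristics and discarding the others. Then, on $I_*$, we have $F^\flat=\O(K^C\varrho)$ and $\LL^{-1}F=F^\flat+\O(\kappa^{-1/2}\varrho)$.
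\end{lemma}

\begin{proof}
On $I_*$ we have $\lambda_0=\lambda_1=0$. By \eqref{ell}, $EF=F^\flat+\O(K^C\varrho/\kappa)$. By \eqref{K} and the first paragraph of the proof of (b), $(I-\LL E)F=\O(K^CN\varrho/\kappa)$, and this term again vanishes before $I_*$. Iterate.
\end{proof}

Finally we define the trace of a profile after the collision. Let $\psi(t)$ increase smoothly from $0$ to $1$ on the window $I_{\rm w}=[t_*+R^2/N,\,t_*+2R^2/N]$, and put
\[
\W Z(x)=\int Z_0(t,x)\,\psi'(t)\,dt .
\]
Write $\p_x=X-(14N)^{-1}\p_t$ and integrate by parts. This shows that $Z_0=\O(\varrho)$ implies $\W Z=\O(\varrho)$, so each derivative of $\W Z$ costs only $K$. This is the reason for using the field $X$.

Let $E'F$ be obtained from $EF$ by subtracting the zero mode $\mathcal U(t,0)[\chi(x/R)\W EF]$. Then $E'$ also satisfies Lemma \ref{linear}(a), and
\begin{equation}\label{Ep}
\W E'F=0\qquad\text{for }|x|\le R .
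\end{equation}
We denote by $\LL'^{-1}$ the corresponding inverse. It satisfies \eqref{crude} and \eqref{Ep}. For both $E$ and $E'$, the values on $[0,11\tau]$ depend only on the values of $F$ on that interval.

\section{Proof of Theorem \ref{main}}

The theorem will follow by iterating the next proposition. We take $C_*$ to be a large multiple of $p$, depending on $\a$. We then take $A$ large, and then $J$ large.

\begin{proposition}\label{step}
Let $k$ be large. Let $u_k^\pm$ be solutions on $[0,T]$ with $u_k^\pm(0)-\B_0\in C_c^\infty$ and $|u_k^\pm|\simeq\B_0$. Assume that
\begin{equation}\label{Hk}
\begin{gathered}
\sup_t\|u_k^\pm-\B\|_{J,N_k^6}\le N_k,\qquad u_k^\pm\in\mathcal S(C_*\log N_k,\,3-1/k),\\
\|u_k^+(0)-u_k^-(0)\|_2\le\e_{k+1}^{20}.
\end{gathered}
\end{equation}
Then there are solutions $u_{k+1}^\pm$ on $[0,T]$, with $u_{k+1}^\pm(0)-\B_0\in C_c^\infty$, which satisfy \eqref{Hk} with $k+1$ in place of $k$. Moreover, with $N=N_{k+1}$,
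\begin{gather}
\sup_t\|u_{k+1}^\pm-u_k^\pm\|_{H^s}\le\kappa^{-1},\qquad|u_{k+1}^\pm-u_k^\pm|\le\big(\tfrac35\one_{\mathcal V}+\kappa^{-1/2}\big)\B_0,\label{c1}\\
|\p_x^j(u_{k+1}^\pm-u_k^\pm)|\le\e^5\qquad\text{for }j\le2,\ \ t\ge12\tau,\ \ |x|\le N_k,\label{c2}\\
\|(u_{k+1}^+-u_{k+1}^-)(2\tau)\|_{L^2(|x|\le N)}\ge\e^4 .\label{c3}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1. Regularization.}
By \eqref{Hk}, Sobolev's inequality and the equation, we can fix $C_0=C_0(\a)$ so that
\[
|\p_{t,x}^\gamma(u_k^\pm-\B)|\le CK^{(1+|\gamma|)/8}\ji x/K^{1/8}\jd^{-J/4}\B_0,\qquad|\gamma|\le J/5 .
\]
Extend $u_k^\pm-\B$ in time. Mollify it in $(t,x)$ at scale $K^{-1/2}$ by a kernel with $J$ vanishing moments, multiply by $\chi(x/K)$, and add $\B$. The resulting functions $v^\pm$ satisfy \eqref{v}. The differences $v^\pm-u_k^\pm$ are $O(K^{-cJ})$, with any fixed number of derivatives and weights. Hence these differences, $\PP(v^\pm)$ and $V_l[v^\pm]-V_l[u_k^\pm]$ are all negligible.

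Since $K^C\tau\le1$, \eqref{diff} gives $\|u_k^+-u_k^-\|_2\le C\e^{20}$ on $[0,12\tau]$. By interpolation,
\begin{equation}\label{f}
f:=v^+-v^-=\O(\e^8)\quad\text{for }t\le12\tau,\qquad f=0\quad\text{for }|x|\ge2K .
\end{equation}
We apply Section 3 with $v=v^-$.

\medskip
\emph{Step 2. The packet.}
Starting from $Z^\sharp$, iterate the map $Z\mapsto Z-E'\M(Z)$. If $\Delta=-E'\M(Z)$, then
\[
\M(Z+\Delta)=\int_0^1\big(I-\M'(Z+\theta\Delta)E'\big)\M(Z)\,d\theta .
\]
By Lemma \ref{linear}, all iterates are packets and the residual gains $K^{-6}$ at each step. We obtain a packet $Z^0$ for which $\M(Z^0)$ is negligible and $\W Z^0=0$ on $|x|\le R$. From now on $\LL=\M'(Z^0)$.

\medskip
\emph{Step 3. The sideband and the auxiliary waves.}
Let $\sigma=\e^4$. Fix a real $\varphi\in C_c^\infty(\R)$ with $\int\varphi=1$ and with vanishing moments of orders $1,\dots,M_0$. The integer $M_0=M_0(\a)$ will be chosen in Step 4. Put $\varphi_K(y)=K^2\varphi(K^2y)$, so that $a=1/2$ on its support.

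Let $\nu_7'=2\nu_c-\nu_7$. On the support of $\varphi_K$, for $t\le\tau_-$, the equation $\LL_0Z=0$ for the pair $\big(e^{-i\vartheta}Z_{\nu_7},\,e^{i\vartheta}\overline{Z_{\nu_7'}}\big)$ is the ODE with matrix
\[
\kappa^2\begin{pmatrix}i&i\\-i&i\end{pmatrix}.
\]
It has the eigenvector $(1,-i)$, with eigenvalue $(1+i)\kappa^2$. The interval $[\tau_-,\tau_+]$ changes the solution only by a relative amount $O(\kappa^2N^{-1/2})$. Thus, propagating by $\mathcal U$ a suitable multiple of $\varphi_K$ times this eigenvector, we obtain a profile $Y^7\in\A(K^C\sigma\rho)$. It has the two modes $\nu_7$ and $\nu_7'$, and
\[
Y^7_{\nu_7}=\sigma\varphi_K(y)\qquad\text{for }\tau_+\le t\le11\tau .
\]

For $j=6,3,-2$ let $Y^j$ be the profile with the single mode $\nu_j$, propagated by $\mathcal U$, whose amplitude for $t\le11\tau$ is
\[
\e\chi\Big(\frac{x-2jN(t-t_*)}{10R}\Big)\quad(j=6,3),\qquad q\big(x+4N(t-t_*)\big)\quad(j=-2).
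\]
Here $q=\O(\e_1)$ is supported in $|x|\le6R$ and will be chosen later, and $\e_1=K^C\e^{3/2}$. The profiles $z^j=Y^j-\LL^{-1}\LL Y^j$ solve $\LL z^j=0$ up to negligible errors. On $[0,11\tau]$ they differ from $Y^j$ by $\O(\kappa^{-1/4})$ times $\sigma$, $\e$, $\e$, $\e_1$, respectively.

We now solve the nonlinear equation by expanding in these four waves. For $\kk=(k_7,k_6,k_3,k_{-2})$ with $|\kk|=1$, let $Z^\kk$ be the corresponding $z^j$. For $|\kk|\ge2$ set
\[
Z^\kk=-\LL^{-1}\sum_{r\ge2}\frac1{r!}\sum_{\kk_1+\dots+\kk_r=\kk}\M^{(r)}(Z^0)\big(Z^{\kk_1},\dots,Z^{\kk_r}\big),
\]
where all $\kk_i\ne0$, and where $\LL'^{-1}$ replaces $\LL^{-1}$ when $k_7=0$. The terms with $k_7=0$ are quiet. The forms $\M^{(r)}(Z^0)$, $r\ge2$, are bounded by $CNB^{-r}\le CN^{1+r/\a}$. By \eqref{crude} and induction,
\begin{equation}\label{Zk}
Z^\kk=\O\big(N^{C_1(|\kk|-1)+1}\,\sigma^{k_7}\e^{k_6+k_3}\e_1^{k_{-2}}\,\rho^{\min(k_7,1)}\big).
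\end{equation}
Recall that $N^{C_1}=\e^{-1/20}$. Summing up to a large order, we define
\[
Z^-=Z^0+\sum_{k_7=0}Z^\kk,\qquad Z^+=Z^-+\sum_{k_7\ge1}Z^\kk .
\]
By Taylor's formula, $\M(Z^\pm)$ is negligible. By \eqref{Ep}, $\W Z^-=0$ on $|x|\le R$.

The spectrum of $Z^\kk$ consists of modes in $\sum r_j\nu_j+\Z\nu_c$, with $|r_j|\le k_j$ and $r_j\equiv k_j\pmod2$. The integer solutions of $r_6\nu_6+r_3\nu_3+r_{-2}\nu_{-2}=\nu_7$ are $(1+5n,\,1-16n,\,1-9n)$, $n\in\Z$. None of them has a zero entry. Hence a term with $k_7=1$ has no zero mode unless $k_6,k_3,k_{-2}\ge1$. With $\mathbf e=(1,1,1,1)$, \eqref{Zk} then gives
\begin{equation}\label{tr}
\W(Z^+-Z^-)=\W Z^{\mathbf e}+\O(\e^{7.9}).
\end{equation}

\medskip
\emph{Step 4. The trace of the collision.}
We compute $\W Z^{\mathbf e}$ up to an error $\O(K^C\kappa^{-1/4}\sigma\e^2\e_1)$. Each $z^j$ is supported in $\T_j$. So the terms $Z^\kk$ with $\kk\in\{0,1\}^4$ and $|\kk|\ge2$ vanish before the collision. During $I_*$ they are supported in $|x|\le CR^2$, where $\B_0\ge K^{-C}$. Those with $k_7=0$ have no zero mode, so that $\LL'^{-1}=\LL^{-1}$ on them.

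Therefore Lemma \ref{slab} applies to all of these terms. Within the allowed error we may keep only their resonant modes and replace $z^j$ by $Y^j$. We may also drop $Z^0$ and $H_0$, replace $\p_x$ by $ijN$, and freeze $b$ and $g$ at $t=t_*$. Put $\beta=\a/2$ and $\zeta=z/b$. The nonlinearity becomes
\begin{equation}\label{non}
g\,b\,\big((1+\zeta)^\beta(1+\bar\zeta)^\beta-1\big)\,\p_x\zeta .
\end{equation}

No signed sum of two of the modes $\nu_7,\nu_6,\nu_3,\nu_{-2}$ is resonant. A direct check shows that the resonant signed sums of three of them are exactly the four rearrangements of $\nu_7=\nu_6+\nu_3+\nu_{-2}$, which is \eqref{res}. The mode $\nu_7'$ produces no resonant mode together with one or two auxiliary waves, and it cannot produce the zero mode.

Let $z_j=b\zeta_j$ denote the amplitude of $Y^j$ in the mode $\nu_j$, and set
\[
\Pi=\zeta_7\bar\zeta_6\bar\zeta_3\bar\zeta_{-2},\qquad c_\a=7\beta(\beta-1)\ne0 .
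\]
By \eqref{non}, the cubic terms $\tilde z_je_{\nu_j}$ solve
\begin{align*}
(\p_t+14N\p_x)\tilde z_7&=iNgb\,c_\a\,\zeta_6\zeta_3\zeta_{-2},\\
(\p_t+2jN\p_x)\tilde z_j&=iNgb\,c_\a\,\zeta_7\bar\zeta_{j'}\bar\zeta_{j''},\qquad\{j,j',j''\}=\{6,3,-2\}.
\end{align*}
Put $\mu_j=2\re(\bar z_j\tilde z_j)$. The zero mode of $Z^{\mathbf e}$ is the time integral of
\begin{equation}\label{zero}
iNgb\,c_\a\big((\beta-2)\Pi+\beta\bar\Pi\big)+\frac{iN\beta gb}{|b|^2}\sum_jj\,\mu_j .
\end{equation}
The first term is the quartic part of \eqref{non}. The second is its quadratic part, evaluated on a cubic and a linear term.

Define
\[
P(x)=N\int\Pi\,dt,\qquad S(x)=2c_\a g|b|^2\im P,\qquad m_j(x)=2jN\int\mu_j\,dt .
\]
The transport equations give $m_7'=S$ and $m_j'=-S$ for $j=6,3,-2$. Each $m_j$ vanishes on the side from which its wave arrives. Hence $\sum m_j=\int_x^\infty S-\int_{-\infty}^xS$. Integrating \eqref{zero}, we find for $|x|\le2R$, within the allowed error,
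\begin{equation}\label{wake}
\frac{\W Z^{\mathbf e}}b=2c_\a g\big(\im P+i(\beta-1)\re P\big)+\frac{i\beta g}{2|b|^2}\Big(\int_x^\infty S-\int_{-\infty}^xS\Big).
\end{equation}
On the support of $z_7z_{-2}$ we have $z_6=z_3=\e$. Therefore
\begin{equation}\label{P}
P(x)=\frac{\sigma\e^2}{14\,b\,\bar b^3}\int\varphi_K(y)\,\bar q\Big(\frac{9x-2y}7\Big)dy
=\frac{\sigma\e^2}{14\,b\,\bar b^3}\Big(\bar q\Big(\frac{9x}7\Big)+\O(K^{-M_0}\e_1)\Big).
\end{equation}

The relation \eqref{wake} is triangular, and it can be inverted because $\beta\ne0,1$. Let $W=\O(\e^{15/2})$ be a function of $x$ supported in $|x|\le2R$, and equate the right side of \eqref{wake} with $W/b$. The real part determines $\im P$, and hence $S$. The imaginary part then determines $\re P$, which we multiply by $\chi(x/2R)$. Finally we read off $q$ from the main term in \eqref{P}.

This defines a real-linear map $W\mapsto q$, with $q=\O(K^C\e^{3/2})$ supported in $|x|\le6R$. The exponents $C$ here do not depend on $M_0$. So for $M_0=M_0(\a)$ large,
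\begin{equation}\label{inv}
\W Z^{\mathbf e}=W+\O(K^{-1}\e^{15/2})\qquad\text{on }|x|\le2R,
\end{equation}
with an error which is linear in $W$.

\medskip
\emph{Step 5. Choice of $q$ and gluing.}
Consider the map
\[
W\longmapsto\chi(x/R)\Big(W-\W(Z^+-Z^-)+\W(e^{-i\Phi}f)\Big).
\]
In the variable $W/\e^{15/2}$ it is a finite sum of multilinear maps. By \eqref{f}, \eqref{tr} and \eqref{inv}, each of them sends arguments in $\O(1)$ to $\O(K^{-1})$. Starting from $W=0$, finitely many iterations give a fixed point up to a negligible error. We fix the corresponding $q$.

In the region $\{|x|\le R,\ t\ge t_*+R^2/N\}$ the profiles $Z^\pm$ reduce to their zero modes. There we put
\[
\Delta^\pm=Z_0^\pm-e^{-i\Phi}(v^\pm-v).
\]
By construction $\int\Delta^\pm\psi'\,dt$ is negligible for $|x|\le R$. We claim that $\Delta^\pm$ is negligible on the two sets
\begin{equation}\label{sets}
\{t\in I_{\rm w},\ |x|\le R\},\qquad\{t\ge t_*+R^2/N,\ R/2\le|x|\le3R/4\}.
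\end{equation}

On the first set, both terms in $\Delta^\pm$ solve $\M=0$ up to negligible errors, by \eqref{model}. So $\p_t\Delta^\pm$ is, up to such errors, a real-linear combination of $\p_x^j\Delta^\pm$, $j\le2$, with coefficients $\O(K^C)$. The window has length $R^2/N$ and the mean of $\Delta^\pm$ is negligible. Hence any bound on $\Delta^\pm$ and its $x$-derivatives improves by the factor $K^C/N$. Iterating proves the claim on this set.

On $R/4\le|x|\le R$ we have $\Delta^\pm=Z_0^\pm$, which is negligible at $t=t_*+R^2/N$. Suppose that $Z_0^\pm=\O(\varrho)$ on such an annulus for all later times, with $\varrho\le N^{-1/2}$. By \eqref{Vsmall}, up to a negligible error,
\[
(\p_t-i\p_x^2)Z_0^\pm=\O\big((K^C\one_{\{t\le12\tau\}}+K^{-20})\varrho\big).
\]
Duhamel's formula with $D(r)$ improves the bound to $\O(K^{-1}\varrho)$, up to a negligible error, on the annulus shrunk by $2K^5$. Since $R=K^{100}$, this can be repeated any bounded number of times. The claim follows.

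Let $\chi_1(x)$ be a cutoff equal to $1$ on $|x|\le R/2$ and supported in $|x|\le3R/4$. Define
\[
U^\pm=v+e^{i\Phi}\big(Z^\pm-\psi(t)\chi_1(x)\Delta^\pm\big).
\]
Where $\psi\chi_1=1$ we have $U^\pm=v^\pm$. Where $\psi\chi_1\ne1$ we are in $\mathcal G$, and $\psi\chi_1\Delta^\pm$ is negligible by the claim. Hence $\PP(U^\pm)$ is negligible. Also
\begin{equation}\label{U}
U^\pm-v^\pm=w_c+w_1+w_2^\pm .
\end{equation}
Here $w_c=e^{i\Phi}Z^0_{\nu_c}e_{\nu_c}=\O(K^8B)e_{\nu_c}$ is supported in $\T_7$. The term $w_1$ is $(1-\psi\chi_1)e^{i\Phi}$ times the other modes of $Z^0$, so its amplitudes are $\O(N^{-1/2}B)$. The term $w_2^\pm$ is $O(\e^{9/10})$, is supported in $|x|\le CN$, and each of its derivatives costs at most $CN^2$. In particular $U^\pm$ satisfies the pointwise hypotheses of Lemma \ref{stab}.

\medskip
\emph{Step 6. The property $\mathcal S$.}
For $t\le\tau_-$ we have $\|V_2[U^\pm]\|_\infty\le C(\a)\kappa^2$. On $[\tau_-,\tau_+]$ this norm is at most $N^{1/2}$. So $[0,\tau_+]$ can be divided into $C(\a)p\log N$ intervals on which the propagator has norm at most $2$.

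For $t\ge\tau_+$ we compare $U^\pm$ with $v^\pm$. We omit the signs, and also $w_2^\pm$, which contributes $O(N^{-1})$ to all quantities below. Let
\[
\Lambda(t)=NB\sup_{x:\,(t,x)\in\T_7}\B_0^{\a-1}.
\]
By \eqref{small}, $\Lambda\le N^{1/2}$. Moreover $\int\Lambda\,dt\le N^{2\eta}$. Indeed $\Lambda\le C\kappa^2$ if $\a\le1$, while $\int\Lambda\,dt\le CBN^{1-m(\a-1)}$ if $\a>1$. We claim that, for $l=1,2$,
\begin{equation}\label{dec}
V_l[U]-V_l[v]=\Xi_l^+e_{\nu_c}+\Xi_l^-e_{-\nu_c}+r_l,\qquad\int_{\tau_+}^T\|r_l\|_\infty\,dt\le\kappa^{-5},
\end{equation}
where $\Xi_l^\pm=\O(K^C\Lambda(t))$ is supported in $\T_7$.

For the local expressions in \eqref{pot}, the terms linear in $\p_xw_c$ are of the first kind. All other terms are $O(\kappa^{-9})$, by \eqref{U} and \eqref{small}. It remains to study $\Psi=\Phi[U]-\Phi[v]$. By \eqref{U} and \eqref{small}, $|\Psi|\le CN^{-10\eta}$. So the factor $e^{-2i\Psi}-1$ in $V_2$ contributes only to $r_2$.

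To estimate $\p_t\Psi$, write
\[
|U|^\a-|v|^\a=\a|v|^{\a-2}\re(\bar vw_c)+\sum_{n\in\Z}G_ne_{n\nu_c}.
\]
By \eqref{small}, $G_n=\O(\kappa^{-9}N^{-1})$, and $G_n$ is supported in $\T_7$ for $n\ne0$. In the oscillating terms we integrate by parts twice in $x$, and then differentiate in $t$. The first term gives contributions of the form $\Xi^\pm e_{\pm\nu_c}$, an error $O(N^{-1/4})$, and a boundary term at $x=0$. The boundary term is $O(N^{1/2})$ and lasts for a time $CR/N$. The terms with $n\ne0$ give $O(\kappa^{-8})$.

For $n=0$, the set $\T_7\cup\{|x|\le R\}$ has width at most $C\kappa R$. It contributes $O(NK^2\cdot\kappa R\cdot\kappa^{-9}N^{-1})$. Off this set the equation for $Z^0$ gives $|\p_tZ^0_0|\le K^CN^{-1/2}B$. So the rest of $|x|\le CN$ contributes $O(K^CN^{-10\eta})$. This proves \eqref{dec}.

We now apply Lemma \ref{pert}, with $M''$ given by the $\Xi$-terms. Let $z$ and $z'$ be free Schr\"odinger waves of unit $L^2$-norm. Split each of them into its frequencies with $|\xi-7N|\le N$ and the rest. Suppose first that both are of the first type. Then $e_{\pm\nu_c}z\bar z'$ and $e_{\pm\nu_c}\bar z\bar z'$ have frequencies of size at least $4N$, so their integrals against $\Xi$ are negligible. For a wave of the second type, Kato's smoothing estimate \cite{KPV} and Galilean invariance give
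\[
\sup_{x_0}\int|z(t,x_0+14Nt)|^2\,dt\le CN^{-1}.
\]
By the Cauchy--Schwarz inequality,
\[
\Big\|\int_{t'}^tM''\Big\|\le K^C(\kappa R/N)^{1/2}\|\Lambda\|_{L^2_t}\le N^{-1/5}.
\]
On the other hand $\int\|M_1\|+\int\|M_2\|\le N^{3\eta}$. Thus on $[\tau_+,T]$ the partition for $u_k^\pm$ also serves for $U^\pm$, with the bound $3-1/k+C\kappa^{-5}$. The total number of intervals is at most $(C_*/p+C(\a)p)\log N+1\le C_*\log N$.

\medskip
\emph{Step 7. Conclusion.}
Let $u_{k+1}^\pm$ be the solutions with data $U^\pm(0)$ given by Lemma \ref{stab}. The first two conditions in \eqref{Hk} follow from that lemma, Step 6 and Lemma \ref{pert}. By \eqref{Zk},
\[
\|U^+(0)-U^-(0)\|_2\le CN^{C_1+1}\sigma\rho(0)\le e^{-\kappa^2\tau}=\e_{k+2}^{20},
\]
which is the third condition.

Since $A$ and $J$ are large, it suffices to check \eqref{c1}--\eqref{c3} with $U^\pm$ and $v^\pm$ in place of $u_{k+1}^\pm$ and $u_k^\pm$. By \eqref{U},
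\[
\|U^\pm-v^\pm\|_{H^s}\le K^C\kappa\,BN^s+N^{-1}\le\kappa^{-2}.
\]
This is the only place where we use $s<1/\a$. The pointwise bound in \eqref{c1} follows from $a\le1/2$ and \eqref{small}. In the region \eqref{c2} we have $U^\pm=v^\pm$.

Finally, at $t=2\tau$ we have $U^+-U^-=e^{i\Phi}Y^7+O(\kappa^{-1/4}\sigma)$. The two modes of $Y^7$ are almost orthogonal, since their frequencies differ by $2\kappa\gg K^2$. So the $L^2$-norm of $U^+-U^-$ on $|y|\le1$ is at least $cK\sigma$. This gives \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi_0\in C_c^\infty(\R)$. Take $\ell$ large, and then a small complex number $c_0$ with $\re c_0>0$ and $-c_0\notin\phi_0(\R)$. This is possible because $\phi_0(\R)$ has planar measure zero. The function
\[
\phi_0+c_0\chi(x/\ell)+(1-\chi(x/\ell))\B_0
\]
vanishes nowhere, equals $\B_0$ for large $|x|$, and is as close to $\phi_0$ in $H^s$ as we wish. Let $u_*$ be the corresponding solution on $[0,T]$ given by Lemma \ref{local}.

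For $k_0$ large, the pair $u_{k_0}^+=u_{k_0}^-=u_*$ satisfies \eqref{Hk}. We apply Proposition \ref{step} repeatedly. The valleys are disjoint and $|u_*|/\B_0\to1$ as $|x|\to\infty$. Hence \eqref{c1} keeps $|u_k^\pm|\simeq\B_0$ with constants independent of $k$, and the iteration can be continued indefinitely.

By \eqref{c1}, $u_k^\pm$ converges to some $u^\pm$ in $C([0,T]:H^s)$. By \eqref{Hk}, $u^+(0)=u^-(0)=:u_0$. Moreover $\|u_0-u_*(0)\|_{H^s}\le\sum_{k>k_0}\kappa_k^{-1}$, so the data obtained in this way are dense.

By \eqref{c2} the convergence holds with two $x$-derivatives, locally uniformly in $t>0$. So $u^\pm$ are classical solutions there, and $|u^\pm|\simeq\B_0$ gives (i). By Lemma \ref{local} each $u_k^\pm$ lies in $C([0,T]:H^\infty)$. This gives (ii), and (iii) follows by passing to the limit.

Finally, $2\tau_k\ge12\tau_l$ for all $l>k$. So \eqref{c2} and \eqref{c3} give, for every $k>k_0$,
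\[
\|(u^+-u^-)(2\tau_k)\|_{L^2(|x|\le N_k)}\ge\e_k^4-CN_k^{1/2}\sum_{l>k}\e_l^5>0 .
\]
Since $\tau_k\to0$, the two solutions differ on every interval $[0,T']$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $s'\ge s$ with $1/2<s'<1/\a$. Any nonempty open set of $H^s$ contains a datum $u_0$ given by Theorem \ref{main} in $H^{s'}$. The smooth data $u_k^\pm(0)$ both converge to $u_0$, while the corresponding solutions have different limits on $(0,\min(T,T'))$.
\end{proof}

\end{document}
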